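\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,paralist,cite}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{cremark}{Remark}
\numberwithin{equation}{section}

\title{Subdiffusive fluctuations, rate of convergence and diameter for greedy
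lattice animals in dimension $d\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the sites of $\Z^d$, $d\ge2$, carry i.i.d.\ weights, and let $N_n$
be the largest total weight of a connected set of $n$ sites that contains the
origin. Let $N$ denote the almost sure limit of $N_n/n$. We prove that
$N_n-nN$ has exponential tails on the scale $n^{\chi}$, for an exponent
$\chi<1/2$ that depends only on $d$. In particular $\Var(N_n)=O(n^{2\chi})$ and
$\E N_n=nN+O(n^\chi)$. The weight may be any semiconvex function of a Gaussian
vector that has an exponential moment; for instance, it may be uniform,
exponential or normal. When the weight has a density, we deduce that the
diameter of the optimal set exceeds $n^{1/d}$ by a power of $n$. The proof
combines a Gaussian convexity inequality with a multiscale gluing construction.
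\end{abstract}

\bigskip
\noindent{\it Running head:} Fluctuations of greedy lattice animals.

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

Consider the problem of \emph{greedy lattice animals} on $\Z^d$, where $d\ge2$:
\begin{equation}\label{Nn}
	N_n:=\max_{A\in\cA_n}\sum_{v\in A}X_v\qquad[n\ge1].
\end{equation}
Here $\{X_v\}_{v\in\Z^d}$ are i.i.d.\ real random variables, an \emph{animal} is
a nonempty, finite, connected subset of $\Z^d$, and $\cA_n$ is the set of
animals that have $n$ sites and contain the origin. The model is due to Cox et
al \cite{CGGK}. Gandolfi and Kesten \cite{GK} for positive weights, and Dembo et
al \cite{DGK} for signed weights, proved under a moment condition that
\begin{equation}\label{LLN}
	\lim_{n\to\infty}N_n/n=N\qquad\text{a.s.,}
\end{equation}
where $N$ is a finite constant. Martin \cite{Martin} weakened the moment
condition, and Baslingker et al \cite{BSV} recently found the exact condition
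for linear growth.

This paper is about the size of the error in \eqref{LLN}. The Efron--Stein
inequality gives $\Var(N_n)=O(n)$, and Talagrand's inequalities give
concentration on the scale $\sqrt n$ for bounded weights; see \cite{Martin}, and
Verges \cite{Verges} for a continuum model. This is the scale on which the weight
of one fixed animal fluctuates. As far as we know, no better bound was
available for $N_n$, not even $\Var(N_n)=o(n)$.

We work under the following hypothesis. There are a standard Gaussian vector $G$
in some $\R^\ell$, a function $f:\R^\ell\to\R$ and a number $\kappa>0$ such that
\begin{equation}\label{hyp}
	X_0\stackrel{\rm d}{=}f(G),\qquad
	x\mapsto f(x)+\tfrac\kappa2|x|^2\ \text{is convex},\qquad
	\E\,\e^{2|X_0|/\kappa}\le2.
\end{equation}
The last condition holds for all large $\kappa$ as soon as $|X_0|$ has an
exponential moment. Thus \eqref{hyp} covers the normal laws [$f$ affine], the
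uniform laws [$f$ an affine image of the normal distribution function], and the
exponential and $\chi^2$ laws and their negatives [$f$ a multiple of $|x|^2$].
It also covers every law on a compact interval whose density is Lipschitz and
strictly positive there, since the increasing map that sends ${\rm N}(0\,,1)$
to such a law has a Lipschitz derivative.

Our main result says that the fluctuation exponent of $N_n$ is strictly less
than $1/2$.

\begin{theorem}\label{th:main}
	There exist $\chi=\chi(d)<1/2$ and $C=C(d)$ such that, under \eqref{hyp},
	\[
		\E\exp\left(\frac{|N_n-nN|}{C\kappa n^{\chi}}\right)\le2
		\qquad\text{for every $n\ge1$}.
	\]
	In particular, $\Var(N_n)\le2C^2\kappa^2n^{2\chi}$ and
	$|\E N_n-nN|\le C\kappa n^\chi$.
\end{theorem}

The closest earlier work is on first-passage percolation. There Kesten
\cite{Kesten} proved a linear bound on the variance and asked for a bound of
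order $n^{1-\varepsilon}$. Benjamini et al \cite{BKS} gained a factor $\log n$;
see also \cite{BR,DHS}. A power was gained only recently, for rotationally
invariant continuum models, by Basu et al \cite{BSS} in the plane and by
Armstrong and Bou-Rabee \cite{AB} in all dimensions. The latter authors also
report a lattice version, which is conditional on an unproved regularity and
curvature property of the limit shape. Theorem \ref{th:main} answers the
counterpart of Kesten's question for greedy animals, on the lattice and with no
unproved hypothesis.

The arguments of \cite{BSS,AB} use the triangle inequality and the confinement
of geodesics near a segment. Neither is available for \eqref{Nn}. An animal
branches and has no direction, and the weight of a union of two overlapping
animals can be much less than the sum of their weights. Instead, we deduce
Theorem \ref{th:main} from the following estimate of small exponential moments.

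\begin{theorem}\label{th:mgf}
	There exist $\varepsilon=\varepsilon(d)>0$ and $C=C(d)$ such that, under
	\eqref{hyp},
	\[
		\log\E\,\e^{\lambda(N_n-nN)/\kappa}\le Cn\lambda^{2+\varepsilon}+C\log(2n)
		\qquad\text{for all $n\ge1$ and $\lambda\in[0\,,1/4]$}.
	\]
\end{theorem}

By Chebyshev's inequality, it follows that there is $c=c(d)>0$ such that
\[
	\P\{N_n\ge n(N+\kappa x)\}\le(2n)^C
	\exp\left(-cn\,x^{(2+\varepsilon)/(1+\varepsilon)}\right)
	\qquad\text{for all $x\in[0\,,1]$}.
\]
So the cost of an upward deviation is much more than quadratic near $N$. For
comparison, the bounds that \cite{Verges} obtains from concentration
inequalities in the continuum model are quadratic near the growth constant.

Theorem \ref{th:main} also has a geometric consequence. Hammond \cite{Hammond}
showed that, when $N>0$, the heaviest animal of unrestricted size in a large box
occupies a positive fraction of that box. By contrast, the maximizer in
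\eqref{Nn} is polynomially sparse.

\begin{theorem}\label{th:diam}
	Suppose that \eqref{hyp} holds and that $X_0$ has a density. Let $A_n$ be
	the a.s.-unique maximizer in \eqref{Nn}, and set $\theta:=\frac12-\chi$.
	Then there exist $c,C>0$, depending on $d$ and the law of $X_0$, such that
	\[
		\P\left\{\diam A_n\le n^{(1+\theta)/d}\right\}\le C\exp(-cn^{\theta/2})
		\qquad\text{for every $n\ge1$}.
	\]
\end{theorem}

Let us describe the proof of Theorem \ref{th:mgf}. Chen \cite{Chen} proved that
$\lambda^{-1}\log\E\,\e^{\lambda F(G)}$ is convex in $\lambda$ when $F$ is
convex. We note that this remains true for semiconvex $F$ after a change of
parameter. If Theorem \ref{th:mgf} were false, then the growth rate of this
function for $F=N_n$ would be almost linear over a long range of small
$\lambda$. We cut a large animal into pieces and find a family of pieces whose
best weight is almost optimal at the top of that range. By convexity it is
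almost optimal down to $\lambda=0$, and so it has the exponential moments of a
centered normal variable. One can then beat the constant $N$ by choosing between
independent copies of this family, which is absurd.

The difficulty is the entropy of the positions of the pieces. Specifying them
exactly costs a logarithm of the scale, and the argument cannot afford that
loss. We therefore specify positions only up to a fixed fraction of the diameter
of a piece. We then show, by induction on the distance, that the resulting gaps
can be closed at a small cost by animals which avoid the pieces.

\begin{cremark}
	Our value of $\chi$ is very close to $1/2$, and we prove no lower bound on
	the fluctuations. Condition \eqref{hyp} forces the support of $X_0$ to be an
	interval, so two-valued weights are not covered. We glue animals at their
	extreme points, and so the proof does not apply to greedy self-avoiding
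	paths. For the same reason it does not apply to the shortest path through
	$n$ Poisson points, for which Aldous and Krikun \cite{AK} asked for a
	sublinear variance bound.
\end{cremark}

The paper is arranged in the following way. Section \ref{sec:prelim} presents the
general inequalities that we need, and Section \ref{sec:cg} shows how to join
animals and how to cut them. Theorems \ref{th:mgf}, \ref{th:main} and
\ref{th:diam} are proved in Sections \ref{sec:mgf}, \ref{sec:main} and
\ref{sec:diam} respectively. Two deterministic lemmas are left to the Appendix.

We end the Introduction with some notation. We write $e_1,\ldots,e_d$ for the
standard basis, $x_\perp:=(x_2\,,\ldots,x_d)$, and $\|\cdot\|$ for the maximum
norm, in which all diameters are measured. A \emph{family} is a nonempty finite
set of animals. For a family $\cA$ we set
\[
	H(\cA):=\max_{A\in\cA}\sum_{v\in A}X_v
	\qquad\text{and}\qquad\vol(\cA):=\max_{A\in\cA}|A|.
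\]
Outside Section \ref{sec:diam}, the letters $c$ and $C$ denote positive
constants that depend only on $d$ and may change from line to line. We divide
the weights by $\kappa$, and so assume from now on that $\kappa=1$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Exponential means}

For $a\in[-\frac12\,,\frac12]$ let $\lambda(a):=a/(1-a)$. For a random variable
$Y$, define
\[
	\Phi_a(Y):=\frac1{\lambda(a)}\log\E\,\e^{\lambda(a)Y}\quad\text{if $a\ne0$},
	\qquad\Phi_0(Y):=\E Y.
\]
These numbers are finite when $Y=H(\cA)$, because $\E\exp(2|H(\cA)|)<\infty$.
The quantity $\Phi_a(Y)$ is nondecreasing in $a$ and in $Y$, and is additive
over independent summands. If $0<a\le\frac12$, then $a\le\lambda(a)\le2a$ and
$|\lambda(-a)|\ge a/2$. We bound a maximum of exponentials by their sum to see
that, for such $a$,
\begin{align}
	\Phi_a\Big(\max_{1\le i\le J}Y_i\Big)
		&\le\max_{1\le i\le J}\Phi_a(Y_i)+\frac{\log J}{a},\label{max}\\
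	\E\Big(\min_{1\le i\le J}Y_i\Big)
		&\ge\min_{1\le i\le J}\Phi_{-a}(Y_i)-\frac{2\log J}{a}.\label{min}
\end{align}

\subsection{Gaussian convexity}

Let $\gamma$ be the standard Gaussian measure on a Euclidean space, and let
$\Ent(\nu)$ be the relative entropy of a probability measure $\nu$ with respect
to $\gamma$. We use the following representation, due to F\"ollmer; see Lehec
\cite[Proposition 1, Theorem 2 and \S2.5]{Lehec}. If $\beta$ is a Brownian motion
on a filtered probability space, $\xi$ is an adapted square-integrable process,
and $\nu$ is the law of $\beta_1+\int_0^1\xi_t\,\d t$, then
\begin{equation}\label{follmer}
	\Ent(\nu)\le\frac12\E\int_0^1|\xi_t|^2\,\d t.
\end{equation}
Moreover, every $\nu$ of finite entropy arises in this way, on some filtered
space, with equality in \eqref{follmer}.

The next lemma is a semiconvex version of Chen \cite[Theorem 1]{Chen}, and its
proof follows his idea of rescaling an optimal drift. See Paouris and Valettas
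\cite{PV} for an earlier use of convexity to control lower tails.

\begin{lemma}\label{lem:convex}
	Let $Y=H(\cA)$ for a family $\cA$. Then $a\mapsto\Phi_a(Y)$ is convex on
	$[0\,,\frac12]$. Moreover, for $0<a\le\frac14$,
	\begin{equation}\label{extrap}
		\E Y\ge2\Phi_a(Y)-\Phi_{2a}(Y)\qquad\text{and}\qquad
		\Phi_{-a}(Y)\ge2\E Y-\Phi_a(Y).
	\end{equation}
\end{lemma}

\begin{proof}
	The law of $Y$ is that of $F(x):=\max_{A\in\cA}\sum_{v\in A}f(x_v)$ under
	$\gamma$. The function $F(x)+\frac12|x|^2$ is convex, being a maximum of
	convex functions. Since $\int\e^{2|F|}\,\d\gamma<\infty$, the function $F$ is
	integrable under every $\nu$ of finite entropy. The Gibbs variational
	principle states that, for such $\nu$ and $|\lambda|\le1$,
	\begin{equation}\label{gibbs}
		\lambda\int F\,\d\nu-\Ent(\nu)\le\log\int\e^{\lambda F}\,\d\gamma,
	\end{equation}
	with equality for the measure $\nu_\lambda\propto\e^{\lambda F}\gamma$, which
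	has finite entropy.

	Fix $a$ with $0<|a|\le\frac12$. Represent $\nu_{\lambda(a)}$ with equality in
	\eqref{follmer}, and write the drift as $a\xi$. Let $U:=\int_0^1\xi_t\,\d t$
	and $I:=\E\int_0^1|\xi_t|^2\,\d t$, and define
	\[
		\psi(b):=\E F(\beta_1+bU)+\tfrac12(b^2-b)I\qquad\text{for $|b|\le\tfrac12$}.
	\]
	This function is convex, because $b\mapsto F(\beta_1+bU)+\frac12b^2|U|^2$ is
	convex and $I\ge\E|U|^2$. Also, $\psi(0)=\E Y$ and
	\[
		\lambda(b)\psi(b)=\lambda(b)\E F(\beta_1+bU)-\tfrac12b^2I
		\le\lambda(b)\Phi_b(Y),
	\]
	by \eqref{follmer} for the drift $b\xi$ and \eqref{gibbs}. Equality holds when
	$b=a$.

	If $a>0$, then $\psi$ is a convex minorant of $b\mapsto\Phi_b(Y)$ on
	$[0\,,\frac12]$ that touches it at $a$. This proves the convexity, and hence
	the first inequality in \eqref{extrap}. If $a<0$, then
	$\Phi_a(Y)+\Phi_{-a}(Y)\ge\psi(a)+\psi(-a)\ge2\psi(0)$, which is the second.
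\end{proof}

\subsection{The Harris and BK inequalities}

Harris' inequality \cite{Harris} states that nondecreasing functions of
independent random variables are positively correlated. Together with Jensen's
inequality, it shows that
\begin{equation}\label{harris}
	\Phi_a(Y+Z)\ge\Phi_a(Y)+\E Z\qquad\text{for $0\le a\le\tfrac12$},
\end{equation}
whenever $Y$ and $Z$ are integrable nondecreasing functions of the weights. In the
other direction we have a form of the inequality of van den Berg and Kesten
\cite{BK}. We recall the usual splitting proof.

\begin{lemma}\label{lem:BK}
	Let $\cA,\cB_1,\ldots,\cB_k$ be families. Suppose that every member of $\cA$
	is a disjoint union $B_1\cup\cdots\cup B_k$ with $B_j\in\cB_j$. Then
	$\Phi_a(H(\cA))\le\sum_{j=1}^k\Phi_a(H(\cB_j))$ for $0\le a\le\frac12$.
\end{lemma}

\begin{proof}
	Let $X,X^1,\ldots,X^k$ be independent copies of the field of weights. For a
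	finite set $V$, let $Y_V$ be the largest total weight of a pairwise disjoint
	tuple $(B_1\,,\ldots,B_k)\in\prod_j\cB_j$, where $v\in B_j$ has weight
	$X_v^j$ if $v\in V$ and $X_v$ otherwise. Fix $v\notin V$, and condition on all
	the weights at the other sites. There are
	$c_0,\ldots,c_k\in[-\infty\,,\infty)$ such that
	\[
		Y_V=c_0\vee\max_{j\ge1}(c_j+X_v)\qquad\text{and}\qquad
		Y_{V\cup\{v\}}=c_0\vee\max_{j\ge1}(c_j+X_v^j).
	\]
	Keep only an index $j\ge1$ with the largest $c_j$ to see that
	$Y_{V\cup\{v\}}$ dominates $Y_V$ stochastically. Now $H(\cA)\le Y_\varnothing$.
	And if $V$ is large enough, then $Y_V$ is at most a sum of independent copies
	of $H(\cB_1),\ldots,H(\cB_k)$.
\end{proof}

\section{Concatenation and coarse graining}\label{sec:cg}

Define
\[
	\varphi(a):=\limsup_{n\to\infty}\frac{\Phi_a(N_n)}{n}
	\qquad\text{for $0\le a\le\tfrac12$}.
\]
Every member of $\cA_n$ is the range of a walk of $2n-2$ steps from the origin,
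so $|\cA_n|\le(2d)^{2n}$. Hence $-C\le\E X_0\le\varphi(0)\le\varphi(\frac12)\le C$.
The function $\varphi$ is nondecreasing, and it is convex by Lemma
\ref{lem:convex}.

From now on we replace $X_v$ by $X_v-\varphi(0)$. This does not affect the
results of Section \ref{sec:prelim}, and it ensures that
\begin{equation}\label{phi}
	\E X_0\ge-C\qquad\text{and}\qquad 0\le\varphi(a)\le Ca
	\quad\text{for $0\le a\le\tfrac12$}.
\end{equation}
We will prove Theorems \ref{th:main} and \ref{th:mgf} for these weights with $0$
in place of $N$. The first of these results then shows that $N=0$.

Let $x,y\in\Z^d$ satisfy $x_1<y_1$. A \emph{bridge from $x$ to $y$} is an animal
that lies in the slab $\{v:x_1\le v_1<y_1\}$ and contains $x$ and $y-e_1$. A
family of bridges from $x$ to $y$ and a family of bridges from $y$ to $z$ can be
\emph{concatenated}, by forming all unions of one member of each. The result is a
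family of bridges from $x$ to $z$. The two slabs are disjoint, so the two values
of $H$ are independent, and they add under concatenation.

\begin{lemma}\label{lem:chain}
	If $\cA$ is a family of bridges from $x$ to $y$, then
	\begin{equation}\label{chain}
		\Phi_a(H(\cA))\le\vol(\cA)\,\varphi(a)\qquad\text{for $0\le a\le\tfrac12$}.
	\end{equation}
	In particular, $\E H(\cA)\le0$. Moreover,
	\begin{equation}\label{upper}
		\Phi_a(N_n)\le n\varphi(a)+\frac{2d\log(2n)}{a}
		\qquad\text{for $n\ge1$ and $0<a\le\tfrac12$}.
	\end{equation}
\end{lemma}

\begin{proof}
	We may assume that $x=0$. Let $M:=\vol(\cA)$ and $a>0$. Concatenate $j$
	translates of $\cA$ and use \eqref{max} to find that
	\[
		j\Phi_a(H(\cA))\le\Phi_a\Big(\max_{n\le jM}N_n\Big)
		\le\max_{n\le jM}\Phi_a(N_n)+\frac{\log(jM)}{a}.
	\]
	Divide by $j$ and let $j\to\infty$. Since $\varphi(a)\ge0$, we obtain
	\eqref{chain}. The case $a=0$ follows from \eqref{phi} on letting
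	$a\downarrow0$. Finally, every animal is a bridge from a leftmost site to the
	right neighbor of a rightmost site. So $\cA_n$ is a union of at most
	$(2n)^{2d}$ families to which \eqref{chain} applies, and \eqref{max} gives
	\eqref{upper}.
\end{proof}

Next we cut animals into pieces. For an integer $h\ge1$ let
$Q_h:=\{0\,,\ldots,h-1\}^d$. A family $\cB$ is an \emph{$h$-block} if there is
$z\in\Z^d$ such that every $B\in\cB$ has sites $B^-$ and $B^+$ with
\begin{equation}\label{block}
	B^-\in Q_h,\qquad B^+\in z+Q_h,\qquad B^+_1-B^-_1=\diam B.
\end{equation}
Then $B^-$ is a leftmost site of $B$ and $B^+$ is a rightmost one. Note that a
$1$-block is a family of bridges from $0$ to $z+e_1$. The following is a skeleton
count of the kind used in \cite{CGGK} and by Alexander \cite{Alexander}.

\begin{lemma}\label{lem:cg}
	Let $n,k,h,R,\Delta$ be positive integers with $h\le R$, and let
	$0<a\le\frac12$. Let $\cC\subseteq\cA_n$ be a family, each member of which
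	comes with a partition into $k$ animals of diameter at most $R$. Then there
	are a member of $\cC$, with parts $B_1,\ldots,B_k$, and $h$-blocks
	$\cB_1,\ldots,\cB_k$ with the following properties. The block $\cB_j$ contains
	an isometric copy of $B_j$; the size of each of its members differs from
	$|B_j|$ by less than $\Delta$; and
	\[
		\Phi_a(H(\cC))\le\sum_{j=1}^k\Phi_a(H(\cB_j))
		+\frac{Ck}{a}\left[\log\frac{2R}{h}+\log\left(1+\frac{n}{k\Delta}\right)\right].
	\]
\end{lemma}

\begin{proof}
	For each part $B$, choose a coordinate $i$ and sites $B^\pm\in B$ with
	$B_i^+-B_i^-=\diam B$. Give $B$ the label
	\[
		(i\,,x\,,y\,,s):=\left(i\,,\ h\lfloor B^-/h\rfloor\,,\
		h\lfloor B^+/h\rfloor\,,\ \lceil|B|/\Delta\rceil\right),
	\]
	where vectors are rounded coordinatewise. The adjacency graph of the parts of
	$A\in\cC$ is connected. Choose a spanning tree of it, rooted at the part that
	contains the origin, and list the parts in depth-first order. This assigns to
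	$A$ a sequence of $k$ labels.

	We count these sequences. There are at most $4^k$ rooted plane trees with $k$
	vertices. The point $x$ of the root is within distance $R+h$ of the origin, and
	the point $x$ of any other part is within distance $2R+1+h$ of that of its
	parent. Also $\|y-x\|\le R+h$. Given the tree, there are therefore at most
	$(CR/h)^{2dk}$ choices for all the triples $(i\,,x\,,y)$. The numbers $s$ are
	positive integers whose sum is at most $n/\Delta+k$, so there are at most
	\[
		\binom{\lfloor n/\Delta\rfloor+k}{k}\le\e^k\left(1+\frac n{k\Delta}\right)^k
	\]
	choices for them.

	Split $\cC$ according to the label sequence, and let $\cC'$ be a class that
	maximizes $\Phi_a(H(\cC'))$. Let $\cB_j'$ be the set of the $j$th parts of the
	members of $\cC'$. Then \eqref{max} and Lemma \ref{lem:BK} give the stated
	inequality for $\cB_1',\ldots,\cB_k'$. If the $j$th label is
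	$(i\,,x\,,y\,,s)$, translate $\cB_j'$ by $-x$ and exchange the coordinates $1$
	and $i$. This produces an $h$-block $\cB_j$ and does not change the law of $H$.
	Any member of $\cC'$ has the required properties.
\end{proof}

In our applications the number of parts will vary from one animal to another.
By \eqref{max}, we can pass to a subfamily on which that number is constant, at
the cost of decreasing $\Phi_a(H(\cC))$ by at most $a^{-1}\log n$.

\section{Exponential moments: proof of Theorem \ref{th:mgf}}\label{sec:mgf}

Let $K\ge8d$ be a large number, to be chosen in terms of $d$, and define
$\varepsilon\in(0\,,1)$ by
\begin{equation}\label{eps}
	(2K)^\varepsilon=1+K^{-2}.
\end{equation}
We say that $\alpha\in(0\,,\frac14]$ is a \emph{peak} if
\begin{equation}\label{peak}
	\varphi(\alpha)\ge\alpha^2\qquad\text{and}\qquad
	\varphi(t\alpha)\le t^{1+\varepsilon}\varphi(\alpha)
	\quad\text{for $1\le t\le1/(4\alpha)$}.
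\end{equation}

\begin{proposition}\label{pr:peak}
	One can choose $K=K(d)$ and $\alpha_0=\alpha_0(d)>0$ so that there is no peak
	in $(0\,,\alpha_0]$.
\end{proposition}

We argue by contradiction. Until the proposition is proved, $\alpha$ denotes a
peak that is as small as we wish in terms of $d$ and $K$. The constants $c$ and
$C$ depend on neither $K$ nor $\alpha$.

\subsection{Choice of scales}

Define a unit of weight $u$ and a unit of size $m$ by
\[
	u:=1/\alpha\qquad\text{and}\qquad m:=\lceil u/\varphi(\alpha)\rceil.
\]
By \eqref{phi} and \eqref{peak},
\begin{equation}\label{m}
	cu^2\le m\le2u^3\qquad\text{and}\qquad u\le m\varphi(\alpha)\le2u.
\end{equation}
The convexity of $\varphi$, together with \eqref{eps} and \eqref{peak}, yields
\begin{equation}\label{linear}
	\varphi(K\alpha)\ge K\varphi(\alpha)\qquad\text{and}\qquad
	\varphi(t\alpha)\le(1+K^{-2})\,t\varphi(\alpha)\quad\text{for $0\le t\le2K$}.
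\end{equation}

We also need a unit of length. For an animal $A$ and an integer $r$ with
$1\le r\le\diam A$, let $p(A\,,r)$ be the largest number of parts in a partition
of $A$ into animals of diameter at least $r$. Its elementary properties are
listed in Lemma \ref{lem:part}.

\begin{lemma}\label{lem:L}
	There are an integer $L$ with $1\le L<m<(2L+3)^d$, an infinite set
	$\mathcal N$ of integers, and families $\cC_n\subseteq\cA_n$ for
	$n\in\mathcal N$, such that
	\begin{gather}
		p(A\,,L)\ge n/m>p(A\,,L+1)\qquad\text{for all $A\in\cC_n$},\label{C1}\\
		\Phi_{K\alpha}(H(\cC_n))\ge n\varphi(K\alpha)-o(n)
			\qquad\text{as $n\to\infty$ in $\mathcal N$},\label{C2}\\
		\E H(\cC_n)\ge-un/m.\label{C3}
	\end{gather}
\end{lemma}

\begin{proof}
	Let $n>m^d$ and $A\in\cA_n$, so that $\diam A\ge m$. By Lemma \ref{lem:part},
	$p(A\,,1)\ge n/3^d\ge n/m>p(A\,,m)$. So we can choose an integer $L=L(A)<m$ for
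	which \eqref{C1} holds. The same lemma gives $p(A\,,L+1)\ge n/(2L+3)^d$, whence
	$m<(2L+3)^d$.

	Split $\cA_n$ according to the value of $L(A)$. There are fewer than $m$
	classes. By \eqref{max} and the definition of $\varphi$, one value of $L$ gives
	classes $\cC_n$ that satisfy \eqref{C2} along an infinite set of $n$. Along this
	set, \eqref{extrap}, \eqref{m} and \eqref{linear} imply that
	\begin{align*}
		\E H(\cC_n)&\ge2\Phi_{K\alpha}(H(\cC_n))-\Phi_{2K\alpha}(N_n)\\
		&\ge n[2\varphi(K\alpha)-\varphi(2K\alpha)]-o(n)\ge-\frac{4un}{Km}-o(n).
	\end{align*}
	Since $K\ge8$, \eqref{C3} holds once we discard finitely many $n$.
\end{proof}

Fix such an $L$, and note that it is large when $\alpha$ is small. Define
\[
	\rho(r):=(r/L)^{1/4}\qquad\text{for $r\ge1$}.
\]
Since $L\le2u^3$, we have $2\alpha/\rho(1)\le\frac14$ for small $\alpha$.
Therefore \eqref{peak} and \eqref{m} show that
\begin{equation}\label{rough}
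	m\,\varphi\left(\frac{j\alpha}{\rho(r)}\right)\le\frac{2j^2u}{\rho(r)^2}
	\qquad\text{for $1\le r\le L$ and $j=1,2$}.
\end{equation}

\subsection{Analysis of the cost of a connection}

For an integer $r\ge1$, define the diamond
\begin{equation}\label{diamond}
	D_r:=\left\{v\in\Z^d:\ 0\le v_1<r,\ \ 2\|v_\perp\|\le v_1\wedge(r-v_1)\right\}.
\end{equation}
As in \cite{Verges}, diamonds serve to keep animals disjoint. Let $\Lambda\ge1$
be a constant, to be chosen. Let $\cD_r$ be the set of all bridges from $0$ to
$re_1$ that lie in $D_r$ and have at most $\Lambda m\rho(r)^3$ sites. We call $r$
\emph{good} if
\[
	\cD_r\ne\varnothing\qquad\text{and}\qquad\E H(\cD_r)\ge-\Lambda u\rho(r).
\]
The goal of this subsection is the following.

\begin{proposition}\label{pr:good}
	There is $\Lambda=\Lambda(d)$ such that, if the peak $\alpha$ is small enough,
	then every positive integer $r\le27dL$ is good.
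\end{proposition}

The proof is by induction on $r$ and rests on three lemmas. In those lemmas, $C$
does not depend on $\Lambda$. The first one connects points that are not on a
common axis.

\begin{lemma}\label{lem:stair}
	Suppose that every $r\le W$ is good. Let $x,y\in\Z^d$ satisfy
	$d\le y_1-x_1\le W$ and $d\|y_\perp-x_\perp\|\le y_1-x_1$. Then there is a
	family $\cS$ of bridges from $x$ to $y$, all inside
	$\{v:\|v_\perp-x_\perp\|\le W\}$, such that
	\[
		\vol(\cS)\le2d\Lambda m\rho(W)^3\qquad\text{and}\qquad
		\E H(\cS)\ge-2d\Lambda u\rho(W).
	\]
	If $W\le L$, then also $\Phi_{-a}(H(\cS))\ge-8d\Lambda u\rho(W)$ for
	$a=\alpha/\rho(W)$.
\end{lemma}

\begin{proof}
	Lemma \ref{lem:geom} joins $x$ to $y$ by at most $2d$ disjoint diamonds, each of
	length at most $W$. Place an isometric copy of the appropriate $\cD_r$ in each
	of them, and let $\cS$ consist of all unions of one animal from each copy.
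	Each of these animals contains the initial point of its diamond and a neighbor
	of the final point, so the unions are connected. The first two bounds follow
	by summation. If $W\le L$, then \eqref{chain} and \eqref{rough} give
	$\Phi_a(H(\cS))\le4d\Lambda u\rho(W)$. The last bound now follows from the second
	inequality in \eqref{extrap}.
\end{proof}

A \emph{link of length $w$} is a bridge from $0$ to $we_1$ that lies in
$\{v:\|v_\perp\|\le w\}$. Our second lemma turns a block, whose endpoints are
known only roughly, into a family of links. It uses dyadic chaining; a similar
chaining for passage times appears in \cite[Section 4]{AB}.

\begin{lemma}\label{lem:link}
	Let $h\ge2$ be a power of $2$ with $dh\le L$, and suppose that every $r\le dh$
	is good. Let $\cB$ be an $h$-block and let $B_0\in\cB$. Then there is a family
	$\cL$ of links of a common length $w$ such that, for $0\le a\le\frac12$,
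	\begin{gather}
		2\diam B_0\le w\le2\diam B_0+6dh,\label{L1}\\
		\vol(\cL)\le2\vol(\cB)+C\Lambda m\rho(h)^3,\label{L2}\\
		\Phi_a(H(\cL))\ge2\Phi_a(H(\cB))-C\Lambda u\rho(h).\label{L3}
	\end{gather}
	Consequently, by \eqref{chain},
	\begin{equation}\label{L4}
		\Phi_a(H(\cB))\le\left[\vol(\cB)+C\Lambda m\rho(h)^3\right]\varphi(a)
		+C\Lambda u\rho(h).
	\end{equation}
\end{lemma}

\begin{proof}
	Write $h=2^J$. For $v\in Q_h$ and $0\le j\le J$, let
	\[
		v^{(j)}:=2^j\lfloor v/2^j\rfloor-d(2^j-1)e_1.
	\]
	Then $v^{(0)}=v$, while $v^{(J)}=x^*:=-d(h-1)e_1$ does not depend on $v$. For
	$j<J$,
	\[
		v^{(j)}-v^{(j+1)}\in d2^je_1+\{0\,,2^j\}^d.
	\]
	So Lemma \ref{lem:stair} applies with $W_j:=(d+1)2^j\le dh$, and gives a family
	of bridges from $v^{(j+1)}$ to $v^{(j)}$. As $v$ varies, the pair
	$(v^{(j+1)},v^{(j)})$ takes $2^{d(J-j)}$ values. Fix one family for each pair,
	and let $Z_j$ be the least value of $H$ among these families. By \eqref{min}
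	with $a=\alpha/\rho(W_j)$,
	\[
		\E Z_j\ge-\left[8d\Lambda+2d(J-j)\right]u\rho(W_j).
	\]
	Let $Z:=\sum_{j<J}Z_j$. Since $\rho(W_j)\le C2^{-(J-j)/4}\rho(h)$, we find that
	$\E Z\ge-C\Lambda u\rho(h)$.

	By concatenation we obtain, for every $v\in Q_h$, a family $\mathcal F_v$ of
	bridges from $x^*$ to $v$ such that
	\[
		H(\mathcal F_v)\ge Z\qquad\text{and}\qquad
		\vol(\mathcal F_v)\le\sum_{j<J}2d\Lambda m\rho(W_j)^3\le C\Lambda m\rho(h)^3.
	\]
	Let $z$ be as in \eqref{block}. The point reflection
	$v\mapsto z+(h-1\,,\ldots,h-1)-v$ maps $Q_h$ onto $z+Q_h$, and it maps $x^*$ to
	a point $y^*$. It turns the above families into families $\mathcal F'_v$,
	indexed by $v\in z+Q_h$. The members of $\mathcal F'_v$ lie in
	$\{x:v_1<x_1\le y_1^*\}$ and contain $v+e_1$ and $y^*$. They satisfy the same
	bound on the size, and $H(\mathcal F'_v)\ge Z'$, where $Z'$ has the law of $Z$.

	Let $\mathcal M$ be the family of all unions $F\cup B\cup F'$ with $B\in\cB$,
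	$F\in\mathcal F_{B^-}$ and $F'\in\mathcal F'_{B^+}$. The three sets lie in
	consecutive disjoint slabs. Hence $\mathcal M$ is a family of bridges from
	$x^*$ to $y^*+e_1$, and
	\[
		H(\mathcal M)\ge H(\cB)+Z+Z'.
	\]
	The three terms on the right need not be independent, but all of them are
	nondecreasing functions of the weights. Therefore \eqref{harris} gives
	$\Phi_a(H(\mathcal M))\ge\Phi_a(H(\cB))-C\Lambda u\rho(h)$.

	Now concatenate $\mathcal M$ with its mirror image in the hyperplane
	$\{x_1=y_1^*+\frac12\}$, and translate by $-x^*$. The result $\cL$ is a family
	of bridges from $0$ to $we_1$, where
	\[
		w=2(y_1^*-x_1^*+1)=2\left[z_1+(2d+1)(h-1)+1\right].
	\]
	It satisfies \eqref{L2} and \eqref{L3}. Since $|z_1-\diam B_0|\le h-1$, we have
	\[
		2\diam B_0+2dh\le w\le2\diam B_0+(4d+4)h,
	\]
	which implies \eqref{L1}.

	It remains to check the transverse extent. By \eqref{block},
	$\|z_\perp\|\le\diam B_0+h$, and $\diam B\le\diam B_0+2h$ for all $B\in\cB$.
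	Thus $\|x_\perp\|$ is at most $(d+1)h$ on $F$, at most $\diam B_0+3h$ on $B$,
	and at most $\|z_\perp\|+(d+1)h$ on $F'$. Each of these bounds is at most
	$\diam B_0+(d+2)h\le w$. So the members of $\cL$ are links.
\end{proof}

The third lemma finds an inexpensive link at every scale below $L$.

\begin{lemma}\label{lem:cheap}
	Let $h$ be as in Lemma \ref{lem:link}, and let $q$ be an integer with
	$6dh\le q\le L$. Then there is a family $\cL$ of links of a common length
	$w\in[q\,,5q]$ such that
	\[
		\vol(\cL)\le Cm\rho(q)^3+C\Lambda m\rho(h)^3
		\quad\text{and}\quad
		\E H(\cL)\ge-Cu\rho(q)\log(q/h)-C\Lambda u\rho(h).
	\]
\end{lemma}

\begin{proof}
	Write $\rho:=\rho(q)\le1$ and $a:=\alpha/\rho$, so that $1/a=u\rho$. Let
	$n\in\mathcal N$. By Lemma \ref{lem:part} and \eqref{C1}, each $A\in\cC_n$ has a
	partition into
	\[
		k=p(A\,,q)\ge\frac{L}{3q}\cdot\frac nm=\frac{n}{3m\rho^4}
	\]
	animals whose diameters lie in $[q\,,2q]$. Pass to a subfamily $\cC$ on which
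	$k$ is constant. If $n$ is large, then $\log n\le k$, and \eqref{C3} gives
	\[
		\Phi_a(H(\cC))\ge-un/m-u\rho\log n\ge-4ku\rho.
	\]
	Apply Lemma \ref{lem:cg} with $R=2q$ and $\Delta=\lceil n/k\rceil\le2n/k$, and
	write $H_j:=H(\cB_j)$. We obtain
	\begin{equation}\label{avg}
		\frac1k\sum_{j=1}^k\Phi_a(H_j)\ge-Cu\rho\log(q/h)\qquad\text{and}\qquad
		\frac1k\sum_{j=1}^k\vol(\cB_j)\le\frac{3n}{k}\le9m\rho^4.
	\end{equation}
	By \eqref{rough}, $m\varphi(2a)\le8u/\rho^2$. Since $\rho(h)\le\rho$,
	it follows from \eqref{L4} that
	\[
		\frac1k\sum_{j=1}^k\Phi_{2a}(H_j)\le72u\rho^2+C\Lambda u\rho(h).
	\]
	The first inequality in \eqref{extrap} now shows that
	\begin{equation}\label{avg2}
		\frac1k\sum_{j=1}^k\E H_j\ge-Cu\rho\log(q/h)-C\Lambda u\rho(h).
	\end{equation}
	By \eqref{L4} with $a=0$, the numbers $b_j:=C\Lambda u\rho(h)-\E H_j$ are
	nonnegative. Markov's inequality gives an index $j$ for which both $b_j$ and
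	$\vol(\cB_j)$ are at most three times their averages. Those averages are
	bounded in \eqref{avg} and \eqref{avg2}. The block $\cB_j$ has a member $B_0$
	whose diameter lies in $[q\,,2q]$. Apply Lemma \ref{lem:link} to $\cB_j$ and
	$B_0$ to finish.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:good}]
	Let $\Gamma:=10^4d$. Let $\eta\in(0\,,1/(6d))$ be a constant, to be chosen in
	terms of $d$, and set $r_0:=8\Gamma/\eta$. Since $L\le m\le2u^3$,
	\[
		m\rho(r)^3\ge m^{1/4}\qquad\text{and}\qquad u\rho(r)\ge(u/2)^{1/4}
		\qquad\text{for all $r\ge1$}.
	\]
	The straight segment $\{0\,,e_1\,,\ldots,(r-1)e_1\}$ has $r$ sites and mean
	weight at least $-Cr$. So every $r\le r_0$ is good if $\alpha$ is small enough.

	Now let $r_0<r\le27dL$, and suppose that all smaller positive integers are good.
	Set $q:=\lfloor r/\Gamma\rfloor\le L$, and let $h$ be the power of $2$ in
	$(\eta q/2\,,\eta q]$. Then $h\ge2$ and $6dh\le q<r$, so Lemma \ref{lem:cheap}
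	gives a family $\cL$ of links of length $w\in[q\,,5q]$. Define
	\[
		r_1:=\lceil r/1000\rceil,\qquad J:=\lfloor(r-2r_1)/w\rfloor,\qquad
		r_2:=r-r_1-Jw.
	\]
	Then $J\le2\Gamma$ and $2w\le r_1\le r_2\le r_1+w\le r/256$.

	Concatenate $\cD_{r_1}$, then $J$ translates of $\cL$, and then a translate of
	$\cD_{r_2}$. This gives a family $\cD$ of bridges from $0$ to $re_1$. They lie
	in $D_r$: the two end diamonds do, and the links do because $2w\le r_1\le r_2$.
	We have $\rho(r_i)\le\rho(r)/4$ for $i=1,2$, $\rho(q)\le\rho(r)$, and
	$\rho(h)\le\eta^{1/4}\rho(r)$. Therefore,
	\begin{align*}
		\vol(\cD)&\le\left[\frac\Lambda{32}+C+C\eta^{3/4}\Lambda\right]m\rho(r)^3,\\
		-\E H(\cD)&\le\left[\frac\Lambda2+C\log(2/\eta)+C\eta^{1/4}\Lambda\right]u\rho(r),
	\end{align*}
	where $C\ge1$ depends on neither $\eta$ nor $\Lambda$. First choose $\eta$ so
	that $C\eta^{1/4}\le\frac14$, and then set $\Lambda:=4C\log(2/\eta)$. Both
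	brackets are now at most $\Lambda$. Hence $\cD\subseteq\cD_r$, and $r$ is good.
\end{proof}

From now on $\Lambda=\Lambda(d)$ is fixed and is absorbed into $C$.

\subsection{A link with almost Gaussian exponential moments}

\begin{proposition}\label{pr:gauss}
	There are a number $\tau\in[\frac14\,,4d]$ and a family $\cL$ of links of a
	common length $w\le9L$ such that
	\[
		\left|\frac{\Phi_{t\alpha}(H(\cL))}{u}-2\tau t\right|\le\frac{C\log K}{K}
		\qquad\text{for $0\le t\le K$}.
	\]
\end{proposition}

\begin{proof}
	Let $n\in\mathcal N$ and $A\in\cC_n$. By \eqref{C1} and Lemma \ref{lem:part},
	$A$ has a partition into fewer than $n/m$ animals of diameter at most
	$2L+2\le4L$. Split each part that has at least $m$ sites into animals whose
	sizes lie in $[m\,,2dm]$. We obtain a partition of $A$ into $k$ animals, each of
	diameter at most $4L$ and size at most $2dm$, where
	\begin{equation}\label{k}
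		\frac{n}{2dm}\le k\le\frac{2n}{m}.
	\end{equation}

	Let $h$ be the power of $2$ in $(L/(2K^4)\,,L/K^4]$, and let
	$\Delta:=\lceil m/K^2\rceil$. For small $\alpha$ we have $h\ge2$ and
	$\Delta\le2m/K^2$. Also, $6dh\le L$ and $\rho(h)\le1/K$. Pass to a subfamily of
	$\cC_n$ on which $k$ is constant, and apply Lemma \ref{lem:cg} with $a=K\alpha$
	and $R=4L$. Both logarithms in that lemma are at most $C\log K$. By \eqref{C2},
	and since $\sum_j|B_j|=n$,
	\begin{equation}\label{deficit}
		\sum_{j=1}^k\Big[|B_j|\varphi(K\alpha)-\Phi_{K\alpha}(H(\cB_j))\Big]
		\le\frac{Cku\log K}{K}.
	\end{equation}
	Here we have taken $n$ large and used \eqref{k} to absorb the terms of order
	$o(n)$.

	By \eqref{m} and \eqref{linear}, $m\varphi(t\alpha)\le8Ku$ for $t\le2K$. Thus,
	\begin{equation}\label{small}
		\left[\Delta+m\rho(h)^3\right]\varphi(t\alpha)+u\rho(h)\le Cu/K
		\qquad\text{for $0\le t\le2K$}.
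	\end{equation}
	Proposition \ref{pr:good} allows us to use Lemma \ref{lem:link}. By \eqref{L4}
	and \eqref{small}, every term of the sum in \eqref{deficit} is at least $-Cu/K$.
	The parts with fewer than $m/4$ sites have at most $km/4\le n/2$ sites in all. So
	at least $n/(4dm)\ge k/(8d)$ parts have $m/4$ sites or more. It follows that
	there is an index $j$ such that
	\begin{equation}\label{best}
		m/4\le|B_j|\le2dm\qquad\text{and}\qquad
		\Phi_{K\alpha}(H(\cB_j))\ge|B_j|\varphi(K\alpha)-\frac{Cu\log K}{K}.
	\end{equation}

	Let $\cL$ be the family that Lemma \ref{lem:link} builds from $\cB_j$ and the
	copy of $B_j$ in it. Its length is at most $8L+6dh\le9L$. Set
	$\tau:=|B_j|\varphi(\alpha)/u$, which lies in $[\frac14\,,4d]$ by \eqref{m}, and
	\[
		g(t):=\frac{\Phi_{t\alpha}(H(\cL))}{u}-2\tau t\qquad\text{for $0\le t\le2K$}.
	\]
	Let $\delta:=CK^{-1}\log K$, with $C$ large enough. Then \eqref{chain},
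	\eqref{L2}, \eqref{small} and \eqref{linear} show that $g\le\delta$ on
	$[0\,,2K]$. And \eqref{L3}, \eqref{best} and \eqref{linear} show that
	$g(K)\ge-\delta$. The function $g$ is convex by Lemma \ref{lem:convex}. Hence,
	for $0\le t\le K$,
	\[
		g(t)\ge g(K)-\frac{K-t}{K}\left[g(2K)-g(K)\right]\ge-3\delta.\qedhere
	\]
\end{proof}

\subsection{Proof of Theorem \ref{th:mgf}}

\begin{proof}[Proof of Proposition \ref{pr:peak}]
	Let $\cL$, $w$ and $\tau$ be as in Proposition \ref{pr:gauss}, and let
	$\delta=CK^{-1}\log K$ be the error there. We build two families of bridges from
	$0$ to $y:=(6d+1)we_1$.

	The first is the concatenation of $6d+1$ translates of $\cL$. Its value of $H$,
	which we call $V$, satisfies $\E V\ge-(6d+1)\delta u$.

	The second makes a detour through $x:=3dwe_1+3we_2$. It is the concatenation of
	a family from $0$ to $x$, the translate $x+\cL$, and a family from $x+we_1$ to
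	$y$. The two outer families come from Lemma \ref{lem:stair} with
	$W=3dw\le27dL$, which applies by Proposition \ref{pr:good}. Let $V'$ be the sum
	of their values of $H$, and let $T:=H(x+\cL)$. Then
	\[
		\E V'\ge-C_1u,\qquad\text{where }C_1:=4d\Lambda(27d)^{1/4}.
	\]
	The members of $x+\cL$ lie in $\{v_2\ge2w\}$, whereas those of the first family
	lie in $\{v_2\le w\}$. They also avoid the slabs of the two outer families. So
	$T$ is independent of $(V,V')$.

	Next we bound the upper tail of $T$ from below. Let $t:=2(C_1+3)$, and take $K$
	so large that $K\ge2t$ and $\delta\le1$. Let $\lambda:=\lambda(t\alpha)$. Then
	$t\le\lambda u\le2t$ and $2\lambda\le\lambda(2t\alpha)$. By Proposition
	\ref{pr:gauss},
	\[
		\E\,\e^{\lambda T}\ge\e^{\lambda u(2\tau t-1)}\qquad\text{and}\qquad
		\E\,\e^{2\lambda T}\le\e^{2\lambda u(4\tau t+1)}.
	\]
	The Paley--Zygmund inequality gives
	\[
		\P\left\{\e^{\lambda T}\ge\tfrac12\E\,\e^{\lambda T}\right\}
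		\ge\tfrac14\e^{-2\lambda u(2\tau t+2)}
		\ge p_0:=\tfrac14\e^{-4t(8dt+2)}.
	\]
	On that event, $T\ge(2\tau t-2)u\ge(C_1+1)u$. Thus the event
	$E:=\{T\ge(C_1+1)u\}$ has probability at least $p_0$, and $p_0$ depends only
	on $d$.

	Let $\cA$ be the union of the two families. We take the detour exactly when $E$
	occurs. By independence,
	\[
		\E H(\cA)\ge\E\left[V\mathbf 1_{E^c}\right]+\E\left[(V'+T)\mathbf 1_E\right]
		\ge-(6d+1)\delta u+p_0u.
	\]
	Choose $K=K(d)$ so large that, in addition, $(6d+1)\delta<p_0$. Then
	$\E H(\cA)>0$, contrary to Lemma \ref{lem:chain}. All the smallness conditions
	on $\alpha$ involve only $d$ and $K$, and so they define $\alpha_0(d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mgf}]
	Fix $a\in(0\,,\frac14]$. The convex function $\varphi$ is continuous on
	$[a\,,\frac14]$, so the ratio $\varphi(b)/b^{1+\varepsilon}$ attains its maximum
	over that interval at some point $\alpha$. If the maximum exceeds $1$, then
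	$\alpha$ is a peak. In that case $\alpha>\alpha_0$ by Proposition \ref{pr:peak},
	and the maximum is at most $C/\alpha_0$ by \eqref{phi}. We conclude that
	\begin{equation}\label{power}
		\varphi(a)\le Ca^{1+\varepsilon}\qquad\text{for $0\le a\le\tfrac14$}.
	\end{equation}
	Given $\lambda\in(0\,,\frac14]$, apply \eqref{upper} and \eqref{power} with
	$a=\lambda/(1+\lambda)$, and multiply by $\lambda=\lambda(a)\le2a$.
\end{proof}

\section{Fluctuations: proof of Theorem \ref{th:main}}\label{sec:main}

We need a lower bound to go with \eqref{upper}, valid for every $n$.

\begin{lemma}\label{lem:lower}
	$\Phi_a(N_n)\ge-Ca^{-1}\log^2(2n)$ for all $n\ge1$ and $0<a\le\frac12$.
\end{lemma}

\begin{proof}
	Fix an integer $s\ge1$. Since $\varphi(a)\ge0$, there are arbitrarily large $n'$
	with $\Phi_a(N_{n'})\ge-n'/s$. By Lemma \ref{lem:part}, each member of
	$\cA_{n'}$ has a partition into $k\ge n'/(2ds)$ animals whose sizes lie in
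	$[s\,,2ds]$. Pass to a subfamily on which $k$ is constant, and apply Lemma
	\ref{lem:cg} with $h=\Delta=1$ and $R=2ds$. For large $n'$, the average of the
	numbers $\Phi_a(H(\cB_j))$ is at least $-Ca^{-1}\log(2s)$. Hence there is a
	family $\cB^s$ of bridges, with common endpoints and a common size in
	$[s\,,2ds]$, such that
	\[
		\Phi_a(H(\cB^s))\ge-Ca^{-1}\log(2s).
	\]

	We now build a subfamily of $\cA_n$ by concatenation, starting at the origin.
	If $r\ge2d$ sites remain to be placed, we append a translate of $\cB^s$ with
	$s=\lfloor r/(2d)\rfloor$. This uses between $r/(4d)$ and $r$ sites. After at
	most $C\log(2n)$ steps fewer than $2d$ sites remain, and we append those one at
	a time. The lemma follows, because $\Phi_a$ is additive under concatenation and
	$\Phi_a(X_0)\ge\E X_0\ge-C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
	Let $a:=\frac18n^{-1/(2+\varepsilon)}$. By \eqref{power},
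	$n\varphi(2a)\le C/a$. So \eqref{upper} and Lemma \ref{lem:lower} yield
	\[
		-b\le\Phi_a(N_n)\le\Phi_{2a}(N_n)\le b,\qquad\text{where }
		b:=Ca^{-1}\log^2(2n)\ge1/a.
	\]
	The two inequalities in \eqref{extrap} give, in turn, $\E N_n\ge-3b$ and
	$\Phi_{-a}(N_n)\ge-7b$. Let $\lambda:=1/(14b)$. This number is smaller than both
	$\lambda(a)$ and $|\lambda(-a)|$, and therefore
	\[
		\E\,\e^{\lambda|N_n|}\le\e^{\lambda\Phi_a(N_n)}+\e^{-\lambda\Phi_{-a}(N_n)}
		\le2\e^{1/2}\le4.
	\]
	By the Cauchy--Schwarz inequality, $\E\exp(|N_n|/(28b))\le2$. Fix
	$\chi=\chi(d)$ with $1/(2+\varepsilon)<\chi<1/2$. Then $28b\le Cn^\chi$, and the
	main estimate follows with $0$ in place of $N$. It implies that $N_n/n\to0$ a.s.,
	so that indeed $N=0$. The bounds on the variance and the mean follow from
	$\e^x\ge1+x+x^2/2$, valid for $x\ge0$.
\end{proof}

\section{Diameter: proof of Theorem \ref{th:diam}}\label{sec:diam}

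We use the principle, familiar from Wehr and Aizenman \cite{WA} and Newman and
Piza \cite{NP}, that an optimizer which is confined to a small region forces
large fluctuations. In this section the constants may depend on the law of $X_0$.

\begin{proof}[Proof of Theorem \ref{th:diam}]
	It suffices to consider large $n$. We may write $X_v=\psi(g_v)$, where the $g_v$
	are i.i.d.\ standard normal variables and $\psi:\R\to\R$ is nondecreasing. The
	function $\psi$ is differentiable almost everywhere, and it maps
	$\{\psi'=0\}$ to a Lebesgue null set. Since $X_0$ has a density, it follows that
	$\psi'(g_0)>0$ a.s.

	Let $s:=n^{-(1+\theta)/2}$, and call a site $v$ \emph{slow} if
	$\psi(g_v+s)-\psi(g_v)<c_0s$. Given $\eta>0$, we can choose $c_0>0$ so that a
	site is slow with probability at most $\eta$ for all large $n$. Fix $\eta$ so
	small that
	\[
		\P\{\text{some member of $\cA_n$ has at least $n/2$ slow sites}\}
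		\le(2d)^{2n}2^n\eta^{n/2}\le\e^{-n}.
	\]

	Let $V:=\{v\in\Z^d:\|v\|\le n^{(1+\theta)/d}\}$. Let $N_n'$ be the value of
	$N_n$ after $g_v$ is replaced by $g_v+s$ for all $v\in V$. If
	$\diam A_n\le n^{(1+\theta)/d}$, then $A_n\subseteq V$. If in addition $A_n$ has
	fewer than $n/2$ slow sites, then $N_n'-N_n\ge c_0sn/2$. Therefore, the
	probability in the theorem is at most
	\[
		\e^{-n}+\P\{|N_n-nN|\ge c_0sn/4\}+\P\{|N_n'-nN|\ge c_0sn/4\}.
	\]
	Since $sn=n^{\chi+\theta/2}$, Theorem \ref{th:main} bounds the second term by
	$2\exp(-cn^{\theta/2})$. The density of the shifted Gaussian field with respect
	to the original one has second moment $\exp(s^2|V|)\le\exp(3^d)$. By the
	Cauchy--Schwarz inequality, the third term is at most a constant times the
	square root of the second. This completes the proof.
\end{proof}

\section{Appendix}

\begin{lemma}\label{lem:part}
	Let $A$ be an animal, and let $m,q,r$ be positive integers.
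	\begin{compactenum}
		\item If $|A|\ge m$, then $A$ has a partition into animals whose sizes lie in
			$[m\,,2dm]$.
		\item If $\diam A\ge r$, then $A$ has a partition into $p(A\,,r)$ animals
			whose diameters lie in $[r\,,2r]$. Moreover,
			\[
				\frac{|A|}{(2r+1)^d}\le p(A\,,r)\le\frac{|A|}{r+1},\qquad\text{and}\qquad
				p(A\,,q)\ge\frac{r}{3q}\,p(A\,,r)\quad\text{if $q\le r$}.
			\]
	\end{compactenum}
\end{lemma}

\begin{proof}
	Call an animal \emph{large} if it has at least $m$ sites [for Item 1], or if its
	diameter is at least $r$ [for Item 2]. Take a partition of $A$ into as many large
	animals as possible. Let $B$ be a part, and fix a spanning tree of $B$. The
	removal of an edge leaves two subtrees, and by maximality at least one of them is
	not large. Orient the edge away from such a subtree. A finite oriented tree has a
	vertex $v$ with no outgoing edge. The removal of $v$ leaves at most $2d$
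	subtrees. None of them is large, and each contains a neighbor of $v$. Hence
	$|B|\le1+2d(m-1)$ in the first case, and $B\subseteq v+[-r\,,r]^d$ in the second.

	An animal whose diameter lies in $[r\,,2r]$ has between $r+1$ and $(2r+1)^d$
	sites. This gives the two bounds on $p(A\,,r)$. Finally, split each of the
	$p(A\,,r)$ parts into animals whose diameters lie in $[q\,,2q]$. Some coordinate
	takes at least $r+1$ values on the part, and it takes at most $2q+1\le3q$ values
	on each smaller animal. So each part yields at least $r/(3q)$ of them.
\end{proof}

If $x,y\in\Z^d$ differ in exactly one coordinate, and $r=\|y-x\|$, then we write
$D(x\,,y)$ for the image of the diamond \eqref{diamond} under a lattice isometry
that takes $0$ to $x$ and $re_1$ to $y$. It contains $x$ but not $y$.

\begin{lemma}\label{lem:geom}
	Suppose that $W:=y_1-x_1\ge d$ and $\|y_\perp-x_\perp\|\le W/d$. Then there are
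	points $x=x^0,x^1,\ldots,x^J=y$, with $J\le2d$, that have the following
	properties. Consecutive points differ in exactly one coordinate, and by at most
	$W$. The last step is in the direction $e_1$. The diamonds $D(x^{i-1},x^i)$ are
	pairwise disjoint, and they lie in
	$\{v:\,x_1\le v_1<y_1,\ \|v_\perp-x_\perp\|\le W\}$.
\end{lemma}

\begin{proof}
	We may assume that $x=0$. Let $g:=\lfloor W/d\rfloor$, so that $g\ge1$ and
	$\|y_\perp\|\le g$. For $j=2,\ldots,d$ in turn, take the step $ge_1$ and then the
	step $y_je_j$, omitting the latter if $y_j=0$. Finish with the step
	$[W-(d-1)g]e_1$.

	The diamonds in the direction $e_1$ lie in disjoint slabs, whose union is
	$\{0\le v_1<W\}$. On the diamond in the direction $\pm e_j$ we have
	$|v_1-(j-1)g|\le g/4$. So this diamond lies in $\{0\le v_1<W\}$, and it can meet
	only the two diamonds next to it in the sequence. Let $z$ be the corner that it
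	shares with one of these. A common site $v$ would satisfy both
	$2|v_j-z_j|\le|v_1-z_1|$ and $2|v_1-z_1|\le|v_j-z_j|$, which forces $v=z$. But
	$z$ does not belong to the diamond that ends at $z$. This proves disjointness.
	Lastly, every site of every diamond satisfies $\|v_\perp\|\le g+W/4\le W$.
\end{proof}

\end{document}
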